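\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Proposition}[thm]{Proposition}
\newtheorem{Corollary}[thm]{Corollary}
\newtheorem*{genas}{General Assumption}
\theoremstyle{definition}
\newtheorem{Definition}[thm]{Definition}
\newtheorem{Remark}[thm]{Remark}
\newtheorem{Example}[thm]{Example}
\newtheorem{Construction}[thm]{Construction}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\fX}{\mathfrak{X}}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\supp}{supp}

\title[Uniformisation and homotopy types]{Mumford uniformisation, tropical geometry and homotopy types of proper rigid spaces}
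\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
By Mumford's uniformisation, every finite connected graph is homotopy equivalent to a smooth proper non-archimedean curve. Mustafin's generalisation to higher dimension, which is built from the degenerations now called Mustafin varieties, produces only aspherical spaces. In this paper, we prove that in any finite range of degrees the topology of a smooth proper rigid space can be that of an arbitrary finite complex. Over every complete discretely valued field, and for every finite connected complex $\Delta$ and every $r\ge1$, we construct a smooth proper rigid space with strictly semistable reduction whose Berkovich space is homotopy equivalent to the product of $\Delta$ with a $2r$-connected space. This classifies the Postnikov sections of reduction complexes of proper semistable degenerations. The main tool is a toric uniformisation by integral affine manifolds with several sheets over an apartment. The sheets are glued according to an expander code.
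\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Mumford \cite{Mum72a} constructed degenerating curves as quotients of formal schemes attached to trees. Every finite connected graph appears in this way, up to homotopy, as the dual graph of a special fiber. To carry this over to higher dimension, Mustafin \cite{Mus78} replaced the tree by a convex subcomplex of the Bruhat-Tits building of $\mathrm{PGL}_d$. The finite pieces of his construction are the \textit{Mustafin varieties}. Their special fibers were described in terms of tropical convexity by Cartwright, H\"abich, Sturmfels and Werner \cite{CHSW} and by Hahn and Li \cite{HL}. Convex subcomplexes are contractible, so their free quotients are aspherical. This leaves open a basic question behind the theory: which complexes describe the special fiber of a degeneration of a smooth proper space of higher dimension? Equivalently, what can the topology of its Berkovich space be? In this paper, we answer this question for rigid analytic spaces in every finite range of degrees.\vspace{\baselineskip}

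Let $R$ be a discrete valuation ring with field of fractions $K$, residue field $k$ and uniformiser $\varpi$.

\begin{genas}
The ring $R$ is complete. There is no condition on $k$ or on the characteristic of $K$.
\end{genas}

\begin{Definition}[Reduction complexes]
A formal $R$-scheme $\fX$ is \textit{strictly semistable} if it is Zariski locally \'etale over some $\mathrm{Spf}\,R\langle z_0,\dots,z_N\rangle/(z_0\cdots z_l-\varpi)$. Its \textit{strata} are the connected components of the intersections of irreducible components of $\fX_k$. Its \textit{reduction complex}, or dual complex, $\mathcal{D}(\fX)$ has one $l$-simplex for each stratum of codimension $l$ in $\fX_k$.
\end{Definition}

If $\fX$ is proper and strictly semistable, then its generic fiber $X$ is a smooth proper rigid space, and the Berkovich space $|X|$ is homotopy equivalent to $\mathcal{D}(\fX)$. For $1\le r<n$, we put
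\[Z_{n,r}=\{z\in\CC^n:\ \textrm{at most $r$ coordinates of $z$ vanish}\}.\]
This is the complement of finitely many linear subspaces of real codimension $2r+2$, so it is $2r$-connected. The following is our main result.

\begin{thm}\label{thm:main}
Let $\Delta$ be a finite connected simplicial complex and $r\ge1$. There are an integer $n>r$ and a proper strictly semistable formal $R$-scheme $\fX$, with generic fiber $X$ of dimension $3n+1$, such that
\[|X|\simeq\mathcal{D}(\fX)\simeq\Delta\times Z_{n,r}.\]
The homotopy type of $|X|$ does not change under extension of the ground field.
\end{thm}

Recall that the \textit{$m$-type} of a connected space is its $m$-th Postnikov section. It consists of $\pi_1,\dots,\pi_m$ together with the action of $\pi_1$ and the $k$-invariants. Theorem \ref{thm:main} yields a complete classification.

\begin{thm}\label{thm:class}
Let $m\ge1$.
\begin{enumerate}
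\item The $m$-types of connected smooth proper rigid spaces over $K$ with strictly semistable reduction are exactly the $m$-types of finite connected complexes.
\item Let $A_2,\dots,A_m$ be finitely generated abelian groups. There is such a space $X$ with $|X|$ simply connected and $\pi_i(|X|)\cong A_i$ for $2\le i\le m$. The same holds with $H_i(|X|,\ZZ)$ in place of $\pi_i(|X|)$.
\end{enumerate}
\end{thm}

We proceed as follows. For a configuration in one apartment, the Mustafin variety is governed by a polyhedral decomposition of that apartment \cite{CHSW}. We keep this toric mechanism. However, we replace the apartment by a manifold $\Omega$ with several sheets over it, and the linear group by a group $\Gamma$ of monomial birational transformations, which may have torsion. The finiteness condition that we need is that the action is \textit{polyhedral} (Definition \ref{def:poly}).

\begin{thm}\label{thm:unif}
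Let $\Gamma$ act polyhedrally on an affine domain $\Omega$ of dimension $N$. There is a proper strictly semistable formal $R$-scheme $\fX$ of relative dimension $N+1$, with geometrically irreducible strata, such that $\mathcal{D}(\fX)\simeq\Omega/\Gamma$.
\end{thm}

Our domain is built from $n$ copies of the plane $\ZZ[\sqrt2]\otimes\RR$, on each of which a unit acts hyperbolically. One can cut holes along the irrational eigenlines of the unit without losing properness, and these holes encode $\Delta$. The price is one circle in the quotient for each plane. The main difficulty is to remove these circles. Galois conjugation folds a circle to an interval, but it exchanges the eigenlines and so does not preserve the holes. We therefore let each conjugation change signs in many other planes. These signs separate the sheets of $\Omega$, and they allow any $r$ of the circles to be folded at the same time. This turns the $n$-torus into $Z_{n,r}$.\vspace{\baselineskip}

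If one does not ask for a smoothing, then every finite complex is the dual complex of a simple normal crossing variety, by work of Kapovich and Koll\'ar \cite{KK,Kol14}. For compact complex manifolds, Taubes \cite{Tau} realised all finitely presented fundamental groups; the case $m=1$ of Theorem \ref{thm:class} is an analogue of this, without a bound on the dimension. Non-algebraic proper rigid surfaces go back to Ueno \cite{Uen}, and Petrov and Zavyalov \cite{PZ} recently used one of them to show that the cohomology of a smooth proper rigid space need not be formal.

Several of our tools are classical. Theorem \ref{thm:unif} combines Mumford's toric construction \cite{Mum72b,KKMS} with Serre's construction of free actions \cite{Ser}; for rigid spaces attached to affine manifolds, see also \cite{KS,Mac}. The use of units and their infinite fans comes from the complex manifolds of Hirzebruch, Inoue and Sankaran \cite{Hir,Ino,San}, see also \cite{BO}. The majority argument in subsection \ref{sub:frames} is modelled on the decoding of expander codes \cite{SS}. The spaces $Z_{n,r}$ are familiar from toric topology \cite{BP}.

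This paper is structured as follows: Section \ref{sec:pre} collects the results that we use. In section \ref{sec:unif}, we prove Theorem \ref{thm:unif} and a criterion for an action to be polyhedral. In section \ref{sec:const}, we construct the domain attached to $\Delta$ and prove Theorem \ref{thm:main}. In section \ref{sec:class}, we deduce Theorem \ref{thm:class} and say what remains open.

\section{Preliminaries}\label{sec:pre}

\subsection{Semistable models and Berkovich spaces}
\begin{thm}[{\cite{Lut}, \cite[Theorem 5.2]{Ber}}]\label{thm:berk}
Let $\fX$ be proper and strictly semistable. Its generic fiber $X$ is smooth and proper, and $|X|$ deformation retracts onto a subspace homeomorphic to $\mathcal{D}(\fX)$. If the strata are geometrically irreducible, then $|X_{K'}|\simeq\mathcal{D}(\fX)$ for every complete extension $K'$ of $K$.
\end{thm}

We also use the following criterion \cite[Proposition 1.3]{HaL}. An admissible formal scheme with smooth generic fiber is strictly semistable if and only if its special fiber is reduced, the components are Cartier divisors, and any $l+1$ of them intersect in a smooth subscheme of codimension $l$ of the special fiber.

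\subsection{Toric degenerations}\label{sub:toric}
Let $P\subset\RR^N$ be a rational polyhedron containing no line. The closed cone over $P\times\{1\}$ in $\RR^{N+1}$ meets the hyperplane at height $0$ in the recession cone $\rec(P)$. We call $P$ \textit{unimodular} if this cone is generated by part of a basis of $\ZZ^{N+1}$ consisting of vectors of height $0$ or $1$.

Let $R[P]$ be the $R$-span of the monomials $\varpi^a\chi^u$ with $a+u\ge0$ on $P$, and let $\mathfrak{U}_P$ be the $\varpi$-adic completion of $\mathrm{Spec}\,R[P]$. Faces of $P$ give open formal subschemes. If $P$ is unimodular with $l+1$ vertices, then $R[P]$ is obtained from $R[z_0,\dots,z_l]/(z_0\cdots z_l-\varpi)$ by adjoining variables and inverting some of them. So $\mathfrak{U}_P$ is strictly semistable, and the components of its special fiber correspond to the vertices. An element $\gamma\in\mathrm{GL}_N(\ZZ)\ltimes\ZZ^N$ induces a monomial isomorphism $\mathfrak{U}_P\to\mathfrak{U}_{\gamma P}$. We refer to \cite{Mum72b,KKMS} for details.

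A subdivision of a cone complex is \textit{projective} if it is given by the domains of linearity of a rational piecewise linear function which is concave on each cone.

\begin{thm}[\cite{KKMS}]\label{thm:kkms}
Consider a finite conical polyhedral complex with integral structure, and a function $h\ge0$ on it that is integral and linear on each cone. There are a projective subdivision and an integer $\mu\ge1$ such that each new cone is generated by part of a basis of the sublattice $\{h\in\mu\ZZ\}$, and $h$ is $0$ or $\mu$ on each generator.
\end{thm}

When $h$ is positive on all rays, this is \cite[Chapter III, Theorem 4.1]{KKMS}. In general, one first makes all cones smooth by a projective subdivision. Each cone, with its lattice, is then the product of a cone on which $h=0$ and a cone whose rays have $h>0$. One subdivides the subcomplex formed by the cones of the second kind and takes products.

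\subsection{Quotients by finite groups}
\begin{Proposition}[{\cite[Corollary 48]{Kol11}}]\label{prop:ck}
Let $Y'\to Y$ be a finite surjective morphism of separated schemes of finite type over $k$. If every finite subset of $Y'$ lies in an affine open subset, then the same holds for $Y$.
\end{Proposition}

\begin{Lemma}[after Serre \cite{Ser}]\label{lem:serre}
Every finite group $G$ acts freely on a smooth projective $R$-curve with geometrically connected fibers.
\end{Lemma}

\begin{proof}
Let $\mathbb{P}=\mathbb{P}(R[G]^2)$. In the special fiber, the locus where $G$ does not act freely has codimension at least $2$. The projective scheme $\mathbb{P}/G$ is smooth over $R$ on the image of the free locus. By Bertini's theorem, or by \cite{Poo} if $k$ is finite, we can cut its special fiber transversally by hypersurfaces down to a smooth projective curve contained in this image. Lift the equations to $R$. The preimage of the resulting curve in $\mathbb{P}$ is a smooth complete intersection on which $G$ acts freely.
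\end{proof}

\subsection{Nerves}
We use the following gluing principle \cite[Corollary 4K.2]{Hat}. If a map sends each member of an open cover into the corresponding member of an open cover of the target, and is a weak equivalence on all finite intersections, then it is a weak equivalence. The next lemma is a standard consequence.

\begin{Lemma}\label{lem:nerve}
Let $F$ be a finite group and $M$ a metrisable $F$-CW complex. Let $(V_a)$ be an open cover indexed by a finite $F$-set, with $fV_a=V_{fa}$. Suppose that whenever $V_S=\bigcap_{a\in S}V_a$ is non-empty and $H\le F$ stabilises $S$, the fixed set $V_S^H$ is contractible. Then $M$ is $F$-homotopy equivalent to the nerve of the cover.
\end{Lemma}

\begin{proof}
Choose an equivariant partition of unity whose $a$-th function is positive exactly on $V_a$. It defines an equivariant map to the nerve, under which $V_S$ is the preimage of the open star of $S$. The $H$-fixed set of the nerve is covered by the fixed sets of the open stars of the $H$-stable simplices. These sets are contractible, and they are closed under non-empty intersections. So the map is a weak equivalence on $H$-fixed sets for every $H$, and the equivariant Whitehead theorem applies.
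\end{proof}

\section{Uniformisation by affine domains}\label{sec:unif}

\subsection{Polyhedral actions}
An \textit{affine domain} is a Hausdorff space $\Omega$ with a local homeomorphism $\dev:\Omega\to\RR^N$. A \textit{polyhedron in $\Omega$} is a subset that $\dev$ maps homeomorphically onto a closed convex rational polyhedron. Since $\Omega$ is Hausdorff, polyhedra are closed, and two polyhedra that meet agree over the whole intersection of their images.

\begin{Definition}\label{def:poly}
Let $\Gamma\subset\mathrm{GL}_N(\ZZ)\ltimes\ZZ^N$ act on $\Omega$ so that $\dev$ is equivariant. The action is \textit{polyhedral} if there are finitely many polyhedra $P_a$ in $\Omega$ with the following properties.
\begin{enumerate}
\item[(P1)] The $\Gamma$-translates of the interior of $\bigcup_aP_a$ cover $\Omega$.
\item[(P2)] For all $a,b$, only finitely many $\gamma\in\Gamma$ satisfy $\gamma P_a\cap P_b\neq\emptyset$.
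\item[(P3)] There is a fan $\Sigma$ of strongly convex rational cones, invariant under the linear part of $\Gamma$ and with finitely many orbits of cones, such that each $\rec(P_a)$ lies in a cone of $\Sigma$.
\end{enumerate}
The fan $\Sigma$ need not be complete or locally finite.
\end{Definition}

\subsection{Proof of Theorem \ref{thm:unif}}
By (P1) and (P2), the translates $\gamma P_a$ form a locally finite cover of $\Omega$.

\subsubsection{An invariant partition}
Fix finitely many rational affine functions defining each $P_a$, and transport them to the translates, which we index by the pairs $(\gamma,a)$. For $p\in\Omega$, let $\mathcal{H}(p)$ consist of the functions of all translates that meet a translate containing $p$. This is a finite set. Choose a translate $P\ni p$. The \textit{cell} of $p$ is the set of points of $P$ at which all functions in $\mathcal{H}(p)$ have the same sign as at $p$.

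Every point of this cell lies in exactly the same translates as $p$. So the cells do not depend on the choice of $P$, and they form an invariant partition of $\Omega$ into relatively open rational polyhedra. Each $P_a$ is a finite union of cells. If $p'$ lies in the closure of the cell of $p$, then $\mathcal{H}(p')\supset\mathcal{H}(p)$. Hence the closure of a cell is a finite union of cells.

\subsubsection{A simplicial cone complex}
The stabiliser of a cone $\tau\in\Sigma$ permutes its primitive generators, so it acts on $\tau$ through a finite group. There are finitely many orbits of cells. Therefore $\tau$ is the smallest cone of $\Sigma$ containing $\rec(\overline c)$ for only finitely many distinct cones $\rec(\overline c)$, where $c$ runs over the cells. Choose, equivariantly in $\tau$, a finite set of rational linear forms on $\tau$ that cuts out all of these cones.

Now divide the relative interior of each $\tau$ according to the signs of the forms chosen for all $\tau'\supset\tau$. These have only finitely many distinct restrictions to $\tau$, because the pairs $\tau\subset\tau'$ fall into finitely many orbits. We obtain an invariant partition of the support of $\Sigma$. The closure of each part, and each $\rec(\overline c)$, is a finite union of parts.

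Call these parts, placed at height $0$, and the cones over the cells \textit{pieces}. The boundary of a piece is a finite union of pieces of smaller dimension. Take the barycentric subdivision, where the barycentre of a piece is the sum of the primitive generators of its closure. This gives a simplicial cone complex $\mathcal{C}$ with finitely many $\Gamma$-orbits of cones, whose slice at height $1$ is a locally finite polyhedral decomposition of $\Omega$. The rays of a cone of $\mathcal{C}$ come from pieces of different dimensions. It follows that
\begin{equation}\label{equ:inj}
\textrm{no two distinct points of a cone of $\mathcal{C}$ are $\Gamma$-equivalent.}
\end{equation}
So $\mathcal{C}/\Gamma$ is a finite conical polyhedral complex with integral structure.

\subsubsection{Projective stars and unimodularity}
Let $\sigma\in\mathcal{C}$ be a cone that is not contained in height $0$. Since $\Omega$ is a manifold, the cones containing $\sigma$ form a complete finite fan modulo the span of $\sigma$. Choose, equivariantly in $\sigma$, a finite set of rational linear forms $l$ on this quotient whose kernels include the spans of all walls. On the cones containing $\sigma$, put
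\[f_\sigma=Mu_\sigma-\sum|l|,\qquad g_\sigma=\min(f_\sigma,t_\sigma).\]
Here we use the coordinates given by the primitive generators of each cone: $t_\sigma$ is the minimum of the coordinates belonging to $\sigma$, and $u_\sigma$ is the sum of the other coordinates. The integer $M$ is so large that $f_\sigma\ge0$. Then $g_\sigma$ is concave on each cone and extends continuously by zero to $\mathcal{C}$.

The function $\sum_\sigma g_\sigma$ defines an invariant projective subdivision. Near the relative interior of $\sigma$ we have $g_\sigma=f_\sigma$, so there the subdivision refines the arrangement of the hyperplanes $l=0$. The fan of a hyperplane arrangement is projective. Thus, after this and any further projective subdivision, the star of every vertex in $\Omega$ is a projective fan.

We apply Theorem \ref{thm:kkms} to the quotient complex and multiply $\dev$ by $\mu$. The translation parts of $\Gamma$ get multiplied by $\mu$ and stay integral. We obtain an invariant decomposition $\mathcal{P}$ of $\Omega$ into unimodular polyhedra, with finitely many orbits and projective stars, which still satisfies (\ref{equ:inj}). Let $\Omega_b$ be the union of its bounded simplices. Each polyhedron is the product of a simplex and a cone. Shrinking the cones gives an equivariant deformation retraction of $\Omega$ onto $\Omega_b$.

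\subsubsection{The quotient}
Glue the $\mathfrak{U}_P$, $P\in\mathcal{P}$, along common faces. This yields a strictly semistable formal scheme $\widetilde\fX$ with an action of $\Gamma$ and with reduction complex $\Omega_b$. Its components are the projective toric varieties of the stars of the vertices, and all its strata are toric varieties.

The group $\Gamma\subset\mathrm{GL}_{N+1}(\ZZ)$ is residually finite. By (P2), it therefore has a normal subgroup $\Gamma'$ of finite index whose non-trivial elements move the closed star of every vertex off itself. So $\fX'=\widetilde\fX/\Gamma'$ exists as a formal scheme of finite type. Its special fiber is a finite union of projective varieties, hence it is proper.

Let $G=\Gamma/\Gamma'$, and let $\mathfrak{Y}$ be the completion of the curve in Lemma \ref{lem:serre}. The diagonal action of $G$ on $\fX'\times\mathfrak{Y}$ is free. By Proposition \ref{prop:ck}, applied to the disjoint union of the components, each orbit lies in an affine open subset. Hence
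\[\fX=(\fX'\times\mathfrak{Y})/G\]
is a proper formal scheme, and the quotient map is finite \'etale. By (\ref{equ:inj}), distinct components of $\fX'\times\mathfrak{Y}$ in one $G$-orbit are disjoint. So $\fX$ is strictly semistable. Its strata are geometrically irreducible and correspond to the $\Gamma$-orbits of simplices of $\Omega_b$. We conclude that $\mathcal{D}(\fX)=\Omega_b/\Gamma\simeq\Omega/\Gamma$.\qed

\subsection{Domains built from a real quadratic unit}\label{sub:blocks}
A \textit{block} is the plane $B=\RR^2$ with coordinates $(y^+,y^-)$ and with the lattice $\ZZ[\sqrt2]$, embedded by $a+b\sqrt2\mapsto(a+b\sqrt2,a-b\sqrt2)$. Rationality always refers to this lattice. Galois conjugation $y\mapsto\overline y$ exchanges the two coordinates. We put $\lambda=3+2\sqrt2$ and
\[\lambda^ty=(\lambda^ty^+,\lambda^{-t}y^-)\qquad(t\in\RR).\]
This preserves the lattice if $t\in\ZZ$. The cones $\pm\mathrm{cone}(\lambda^a,\lambda^{a+1})$ and $\pm\sqrt2\,\mathrm{cone}(\lambda^a,\lambda^{a+1})$, $a\in\ZZ$, form a fan $\Sigma_B$ that covers the four open quadrants. It is invariant under $\lambda$, $-1$ and conjugation.

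With logarithms to the base $\lambda$ and $\rho=\max(1,|y^+y^-|)^{1/2}$, we define
\[e^+(y)=-\log(|y^+|/\rho),\qquad e^-(y)=\log(|y^-|/\rho),\qquad J(y)=[e^-(y),e^+(y)]\cap\RR.\]
The endpoint $e^\pm(y)$ equals $\pm\infty$ exactly when $y^\pm=0$. The interval $J(y)$ is non-empty, and $J(\lambda^ty)=J(y)-t$. Every non-empty closed interval occurs, with any prescribed signs of the coordinates belonging to its finite endpoints. We write $\pr_J$ for the nearest point projection onto an interval $J$.

For $y\in B^n$ and $t\in\RR^n$, we use this notation blockwise. So $J(y)\subset\RR^n$ is a box with endpoints $e_j^\pm(y)$. Norms on $\RR^n$ are maximum norms. Let $\St(y)\subset B^n$ be the open convex cone of points that have the same sign as $y$ in each non-zero coordinate of $y$.

A \textit{block domain} is an affine domain $\dev:U\to B^n$ with finite fibers such that for each $p\in U$ the cone $\St(\dev p)$ lifts to a neighbourhood $\St(p)$ of $p$. The flow $\lambda^t$ then lifts to $U$. We write $p_j^\pm$, $e_j^\pm(p)$ and $J(p)$ for the data of $\dev p$.

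Let $F$ be a group of automorphisms of $B^n\times\RR^n$, each of which acts on every factor $B\times\RR$ by $(y,x)\mapsto(\pm y,x)$ or by $(y,x)\mapsto(\pm\overline y,-x)$. Suppose that the action of $F$ on $B^n$ is lifted to $U$. Then $\RR^n\rtimes F$ acts on
\[\Omega=U\times\RR^n,\qquad t\cdot(p,x)=(\lambda^tp,x+t),\]
and the subgroup $\Gamma=\ZZ^n\rtimes F$ acts by integral affine maps. The substitution $(p,x)\mapsto(\lambda^{-x}p,x)$ commutes with $F$ and gives a homeomorphism
\begin{equation}\label{equ:untwist}
\Omega/\Gamma\cong\big(U\times(\RR/\ZZ)^n\big)/F.
\end{equation}

Let $Q\subset U$ be the finite set of points with all coordinates in $\{0,\pm1\}$. For $q\in Q$ and $c\ge0$, we put
\[D_q(c)=\{p\in\St(q):\ \mathrm{dist}(0,J(p))\le c,\ \textrm{ and }|e_j^\pm(p)|\le c\textrm{ whenever }q_j^\pm\neq0\}.\]

\begin{Proposition}\label{prop:crit}
Suppose that there are an $F$-equivariant function $s:U\to\RR^n$, finite unions $\omega_q\subset\RR^n$ of rational polyhedral cones for $q\in Q$, and a constant $L$, with the following properties.
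\begin{enumerate}
\item[(N1)] Every $p\in U$ lies in $\lambda^{-x}D_q(0)$ for some $q\in Q$ and $x\in\omega_q$.
\item[(N2)] If $x\in\omega_q$ and $p\in\lambda^{-x}D_q(c)$, then $|s(p)-x|\le Lc$.
\end{enumerate}
Then the action of $\Gamma$ on $\Omega$ is polyhedral.
\end{Proposition}

We call such an $s$ a \textit{normalising function}.

\begin{proof}
The set $D_q(1)$ is a product over the blocks. In the $j$-th factor, the part with $|y^+y^-|\le1$ is a compact subset of $\St(q_j)$. The rest is bounded away from $0$, satisfies $\lambda^{-2}\le|y^+/y^-|\le\lambda^2$, and lies in open quadrants contained in $\St(q_j)$. We cover the first part by the interiors of finitely many small rational polygons. We cover the second by the interiors of slightly wider rational cones in these quadrants, truncated away from $0$. Thus $D_q(1)$ lies in the interior of a finite union $E_q$ of products of rational polygons, and $E_q\subset D_q(c)$ for some $c\ge2$.

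Cut the polygons along the rays of $\Sigma_B$ if they are unbounded, and cut $\RR^n$ into orthants. This writes
\[\bigcup_{q\in Q}E_q\times(\omega_q+[-2,2]^n)\]
as a finite union of polyhedra $P_a$ satisfying (P3), where $\Sigma$ is the product of $\Sigma_B^n$ with the fan of orthants.

By (N1), each point of $\Omega$ is $\RR^n$-equivalent to a point of some $D_q(0)\times\omega_q$. So it is $\ZZ^n$-equivalent to a point of $D_q(1)\times(\omega_q+[0,1]^n)$. This proves (P1).

Finally, let $\beta(p,x)=x-s(\lambda^{-x}p)$. This map $\Omega\to\RR^n$ is equivariant for $\RR^n\rtimes F$. If $p\in D_q(c)$ and $x=x_0+t$ with $x_0\in\omega_q$ and $|t|\le c$, then $\lambda^{-x}p\in\lambda^{-x_0}D_q(2c)$. By (N2), $\beta$ is therefore bounded on all $P_a$. Since $\Gamma$ acts properly on $\RR^n$, we obtain (P2).
\end{proof}

\begin{Example}[A basic case: One block]\label{ex:one}
For $U=B$, the function $s(y)=\pr_{J(y)}(0)$ is normalising. Here $\omega_q$ is $\{0\}$, $\RR_{\le0}$, $\RR_{\ge0}$ or $\RR$ for $q=(0,0)$, $(\pm1,0)$, $(0,\pm1)$ or $(\pm1,\pm1)$ respectively. This function is equivariant for conjugation, and the quotient by $\ZZ\rtimes\ZZ/2$ is contractible. For the half-plane $U=\{y^+>0\}$, the function $s=e^+$ is normalising, with $\omega_q=\RR$. Now conjugation does not act, and the quotient by $\ZZ$ is a circle up to homotopy. In the next section, each block moves between these two kinds of behaviour under the control of the other blocks.
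\end{Example}

\section{The affine domain of a simplicial complex}\label{sec:const}
We fix $\Delta$ and $r$ as in Theorem \ref{thm:main}, and put $d=144r$. After a barycentric subdivision, $\Delta$ is a flag complex, i.e.\ pairwise adjacent vertices span a simplex.

\subsection{Constructing the domain $U$}
\begin{Construction}\label{con:dom}
There are two kinds of blocks, \textit{letters} and \textit{checks}. To each unordered pair $\{\delta,\delta'\}$ of distinct non-adjacent vertices of $\Delta$, we assign its own set $L_{\delta\delta'}$ of $2r+1$ letters. For $j\in L_{\delta\delta'}$ we choose signs $\varepsilon(\delta,j)=-\varepsilon(\delta',j)$.

The set of checks is $\{1,\dots,d\}\times\mathbb{F}_\nu$ for a prime $\nu>d$. Let $n$ be the total number of blocks, which we index by $[n]$. We take $\nu$ so large that $n\le\nu^2-\nu$. The graphs of the $\nu^2$ functions $u\mapsto au+b$ are sets of $d$ checks. Two of them have at most one common element, and each check lies in $\nu$ of them. So we can assign to the blocks $i\in[n]$ distinct graphs $C(i)$ with $i\notin C(i)$. For $I\subset[n]$, put $\overline I=I\cup\bigcup_{i\in I}C(i)$. Then
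\begin{equation}\label{equ:exp}
|C(i)\cap\overline I|\le2|I|\qquad\textrm{for }i\notin I.
\end{equation}

Let $\iota_i$ be the involution of $B^n\times\RR^n$ given by
\[(y_i,x_i)\mapsto(\overline{y_i},-x_i),\qquad y_j\mapsto-y_j\ \textrm{ for }j\in C(i),\]
which fixes all other coordinates. The $\iota_i$ commute and generate a group $F\cong(\ZZ/2)^n$. For $h=\prod_{i\in H}\iota_i$ we write $\supp h=H$. Let $F_I$ be the subgroup generated by the $\iota_i$ with $i\in I$. We will often use that
\begin{equation}\label{equ:flip}
h\textrm{ acts as $-1$ on the block $j$, if }i\in H=\supp h\textrm{ and }j\in C(i)\setminus\overline{H\setminus i}.
\end{equation}

Let $|I|\le r$, and let $\delta$ be a vertex of $\Delta$. A \textit{pattern of type $(I,\delta)$} is a subset $\sigma\subset[n]\times\{\pm\}$ that consists of
\begin{enumerate}
\item the pairs $(j,+)$ for all checks $j\notin\overline I$, and
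\item for each vertex $\delta'\neq\delta$ not adjacent to $\delta$, the pairs $(j,\varepsilon(\delta,j))$ for some choice of $r+1$ letters $j\in L_{\delta\delta'}\setminus I$.
\end{enumerate}
A point $y\in B^n$ \textit{satisfies} $\sigma$ if $\varepsilon y_j^+>0$ for all $(j,\varepsilon)\in\sigma$. Let $U_{I,\delta}$ be the open set of points satisfying some pattern of type $(I,\delta)$. It imposes no condition on the blocks in $\overline I$, so it is $F_I$-invariant.

We view $F$ as the vertex set of a cube, and call a coset $\varphi=gF_I$ with $|I|\le r$ a \textit{face}. We put $V_{\varphi,\delta}=gU_{I,\delta}$ and $V_\varphi=\bigcup_\delta V_{\varphi,\delta}$. Finally, we define
\[U=\Big(\coprod_\varphi V_\varphi\Big)\Big/\sim,\qquad(\varphi,y)\sim(\varphi',y)\iff\varphi\cap\varphi'\neq\emptyset.\]
\end{Construction}

\begin{Lemma}\label{lem:haus}
The relation $\sim$ is an equivalence relation, and $U$ is a block domain on which $F$ acts.
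\end{Lemma}

\begin{proof}
Let $y\in V_{\varphi_0}\cap V_{\varphi_1}\cap V_{\varphi_2}$, where $\varphi_a$ is a coset of $F_{I_a}$. Let $g\in\varphi_0\cap\varphi_1$ and $g'\in\varphi_1\cap\varphi_2$. Then $h=gg'$ lies in $F_{I_1}$. Suppose that $i\in\supp h$ is not in $I_0\cup I_2$. Since $d>6r$, by (\ref{equ:exp}) there is a $j\in C(i)$ outside $\overline{(I_0\cup I_1\cup I_2)\setminus i}$. Both $(gy)_j^+$ and $(g'y)_j^+$ are positive, which contradicts (\ref{equ:flip}). So $h\in F_{I_0\cup I_2}$, which means that $\varphi_0$ meets $\varphi_2$. This proves transitivity.

The $V_\varphi$ are thus open subsets of $U$. Two distinct points with the same image in $B^n$ lie in sets $V_\varphi,V_{\varphi'}$ with $\varphi\cap\varphi'=\emptyset$, and these are disjoint in $U$. So $U$ is Hausdorff. Each $V_\varphi$ contains $\St(y)$ whenever it contains $y$. The group $F$ acts by $f(\varphi,y)=(f\varphi,fy)$.
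\end{proof}

From now on, $\Omega=U\times\RR^n$ and $\Gamma=\ZZ^n\rtimes F$ are as in subsection \ref{sub:blocks}.

\subsection{The homotopy type of the quotient}
\begin{Proposition}\label{prop:top}
We have $\Omega/\Gamma\simeq\Delta\times Z_{n,r}$.
\end{Proposition}

\begin{proof}
Consider the cover of $U$ by the $V_{\varphi,\delta}$. If some sets $V_{\varphi_a,\delta_a}$ have a common point, then the faces $\varphi_a$ meet pairwise. Being faces of a cube, they have a common element $g$. The intersection is then $g\bigcap_aU_{I_a,\delta_a}$.

This is empty if two of the $\delta_a$ are distinct and non-adjacent, since $r+1$ of $2r+1$ letters cannot have one sign while $r+1$ have the other. Otherwise the $\delta_a$ span a simplex, and each block $j$ occurs in the relevant patterns with at most one sign $\varepsilon_j$. In this case the intersection is non-empty, and it is star-shaped with respect to any point with $y_j^+=\varepsilon_j$ for all these $j$. The centres of a star-shaped set form a convex set. So every finite linear group preserving the intersection fixes a centre, and its fixed set is contractible. Lemma \ref{lem:nerve} therefore applies to the smooth $F$-manifold $U$.

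Now let $M=\{t\in\RR^n:\textrm{at most $r$ coordinates vanish}\}$, where $\iota_i$ changes the sign of $t_i$, and let $F$ act trivially on $\Delta$. We cover $\Delta\times M$ by the sets
\[(\textrm{open star of }\delta)\times g\{t:\ t_i>0\textrm{ for all }i\notin I\},\]
indexed by the same pairs $(gF_I,\delta)$. This cover has the same nerve, and Lemma \ref{lem:nerve} applies again. Hence $U$ is $F$-homotopy equivalent to $\Delta\times M$. By (\ref{equ:untwist}), we get
\[\Omega/\Gamma\simeq\Delta\times\big(M\times(\RR/\ZZ)^n\big)/F.\]

The map $(t,x)\mapsto\cosh(t+2\pi\sqrt{-1}\,x)$ identifies $(\RR\times\RR/\ZZ)/\pm1$ with $\CC$, and the locus $t=0$ with $[-1,1]$. So the second factor is the set $Z'$ of points of $\CC^n$ with at most $r$ coordinates in $[-1,1]$. For $|I|\le r$, the inclusion
\[\CC^I\times(\CC\setminus[-1,1])^{[n]\setminus I}\subset\CC^I\times(\CC\setminus0)^{[n]\setminus I}\]
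is a homotopy equivalence. These sets cover $Z'$ and $Z_{n,r}$ respectively and are closed under intersection. By the gluing principle, $Z'\simeq Z_{n,r}$.
\end{proof}

It remains to find a normalising function. We first define it on the open set $U_0=\bigcup_{I,\delta}U_{I,\delta}\subset B^n$, and then extend it to $U$.

\subsection{The normalising function on one sheet}
The idea is to project a large number onto $J(y_i)$ for most blocks $i$, and to lower this number gradually to $0$ when many checks in $C(i)$ are small or negative. This interpolates between the two cases of Example \ref{ex:one}.

\begin{Construction}\label{con:gauge}
Let $y\in U_0$. Put
\[a_{j,\varepsilon}=\begin{cases}\max(0,e_j^+(y))&\textrm{if }\varepsilon y_j^+>0,\\ \infty&\textrm{otherwise,}\end{cases}\qquad\qquad\ell=\min_\sigma\ \max_{(j,\varepsilon)\in\sigma}a_{j,\varepsilon},\]
where $\sigma$ runs over the patterns of all types. Then $0\le\ell<\infty$. A pattern attaining the minimum is \textit{optimal}. For a check $j$, we write $a_j=a_{j,+}$.

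For $\kappa\in\RR_{\ge0}^n$ and $j\in C(i)$, we define
\begin{align*}
m_{ij}(\kappa)&=\min\Big(\ell,\ \max\big(a_j-\ell,\ \max\{\kappa_{i'}:\ i'\neq i,\ j\in\overline{\{i'\}}\}\big)\Big),\\
\Phi_i(\kappa)&=\pr_{[0,3\ell]}\Big(\frac{18}{d}\sum_{j\in C(i)}m_{ij}(\kappa)-3\ell\Big).
\end{align*}
The innermost maximum includes $i'=j$, and $0\le m_{ij}\le\ell$. The constants are chosen so that
\begin{equation}\label{equ:maj}
\begin{aligned}
\Phi_i(\kappa)&=0&&\textrm{if at most $d/6$ of the $m_{ij}(\kappa)$ are non-zero,}\\
\Phi_i(\kappa)&=3\ell&&\textrm{if at least $d/3$ of the $m_{ij}(\kappa)$ equal $\ell$.}
\end{aligned}
\end{equation}
We call $\kappa$ \textit{sparse} if it has at most $r$ non-zero entries. By Lemma \ref{lem:fix} below, $\Phi$ has a unique sparse fixed point $\kappa$. We define
\[\theta_j=\min(2\ell,\,3\ell-\kappa_j),\qquad s^0_j(y)=\pr_{J(y_j)}(\theta_j).\]
An endpoint $e_j^\pm(y)$ is \textit{active} if it equals $s^0_j(y)$.
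\end{Construction}

\begin{Lemma}\label{lem:fix}
Let $y\in U_0$, and let $\sigma$ be an optimal pattern, of type $(I,\delta)$.
\begin{enumerate}
\item The map $\Phi$ has a unique sparse fixed point, and this is supported in $I$.
\item For $(j,\varepsilon)\in\sigma$, the endpoint $e_j^+(y)$ is active.
\item There is an absolute constant $L$ with the following property. If all coordinates of $y'$ have the same signs as those of $y$, and the finite endpoints of $J(y')$ and $J(y)$ differ by at most $c$, then $|s^0(y')-s^0(y)|\le Lc$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\kappa,\kappa'$ be sparse, and let $S$ be the union of their supports. Then $m_{ij}(\kappa)=m_{ij}(\kappa')$ unless $j\in\overline{S\setminus i}$. By (\ref{equ:exp}), there are at most $4r$ such $j\in C(i)$. Hence
\begin{equation}\label{equ:contr}
|\Phi(\kappa)-\Phi(\kappa')|\le\frac{72r}{d}\,|\kappa-\kappa'|=\frac12|\kappa-\kappa'|.
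\end{equation}
If $\kappa$ is supported in $I$ and $i\notin I$, then $m_{ij}(\kappa)=0$ for $j\notin\overline I$, because $a_j\le\ell$ for these $j$. So $\Phi_i(\kappa)=0$ by (\ref{equ:exp}) and (\ref{equ:maj}). Thus $\Phi$ preserves the set of vectors supported in $I$, and (1) follows from Banach's fixed point theorem and (\ref{equ:contr}).

For $(j,\varepsilon)\in\sigma$ we have $j\notin I$. So $\theta_j=2\ell\ge a_{j,\varepsilon}\ge e_j^+(y)$, which gives (2).

In (3), the finite $a_{j,\varepsilon}$ and $\ell$ change by at most $c$. For fixed $\kappa$, the vector $\Phi(\kappa)$ then changes by at most a constant multiple of $c$. By (\ref{equ:contr}), so does the fixed point, and hence so do $\theta$ and $s^0$.
\end{proof}

The key property of $s^0$ is that it depends only on the active endpoints.

\begin{Lemma}\label{lem:active}
Let $y\in U_0$ and $y'\in B^n$ with $s^0(y)\in J(y')$. Suppose that for each active endpoint $e_j^\pm(y)$ we have $e_j^\pm(y')=e_j^\pm(y)$, and that the corresponding coordinates of $y$ and $y'$ have the same sign. Then $y'$ satisfies every optimal pattern of $y$, and $s^0(y')=s^0(y)$.
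\end{Lemma}

\begin{proof}
We mark the data of $y'$ with a prime. If $e_j^+(y)$ is active, then $a'_{j,\varepsilon}=a_{j,\varepsilon}$. If it is not, then $\theta_j\le s^0_j(y)\le\min(e_j^+(y),e_j^+(y'))$. In both cases,
\begin{equation}\label{equ:trunc}
\min(a'_{j,\varepsilon},\theta_j)=\min(a_{j,\varepsilon},\theta_j).
\end{equation}
Let $\sigma$, of type $(I,\delta)$, be optimal for $y$. By Lemma \ref{lem:fix} (2), $y'$ satisfies $\sigma$, and $\ell'\le\ell$.

Suppose that $\ell'<\ell$, and let $\sigma'$, of type $(I',\delta')$, be optimal for $y'$. Some $(i,\varepsilon)\in\sigma'$ has $a_{i,\varepsilon}\ge\ell>a'_{i,\varepsilon}$. Note that $i\notin I'$. By (\ref{equ:trunc}), we have $\theta_i<\ell$, so $\kappa_i>0$. By (\ref{equ:maj}), more than $d/6>4r$ of the $m_{ij}(\kappa)$ are non-zero. We can therefore choose $j\in C(i)$ with $m_{ij}(\kappa)\ne0$ and $j\notin\overline{I\setminus i}\cup\overline{I'}$. As $\kappa$ is supported in $I$, this forces $a_j>\ell$ and $\kappa_j=0$. Thus $\theta_j=2\ell>\ell$, and (\ref{equ:trunc}) gives $a'_j>\ell$. But $(j,+)\in\sigma'$, so $a'_j\le\ell'$. This contradiction shows that $\ell'=\ell$.

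Next, the numbers $m_{ij}(\kappa)$ are the same for $y$ and $y'$. Indeed, if $\theta_j<2\ell$, then $\kappa_j>\ell$ and both equal $\ell$. If $\theta_j=2\ell$, we use (\ref{equ:trunc}) and the fact that $m_{ij}$ depends on $a_j$ only through $\min(a_j,2\ell)$. So $\kappa$ is also the fixed point for $y'$, and $\theta'=\theta$.

Finally, $s^0_j(y)$ lies in $J(y'_j)$. If $\theta_j>s^0_j(y)$, then $s^0_j(y)$ is the upper endpoint of $J(y_j)$, hence also of $J(y'_j)$. The case $\theta_j<s^0_j(y)$ is analogous. In all cases $\pr_{J(y'_j)}(\theta_j)=s^0_j(y)$.
\end{proof}

\subsection{Gluing the sheets}\label{sub:frames}
\begin{Definition}
Let $p\in U$ and $y=\dev p$. An element $g\in F$ is a \textit{frame} at $p$ if it lies in a face $\varphi$ with $p\in V_\varphi$, and if for every $i\in[n]$ at most $d/2$ checks $j\in C(i)$ have $(gy)_j^+<0$.
\end{Definition}

If $g$ is a frame at $p$, then $gy\in U_0$, and $gf$ is a frame at $fp$ for all $f\in F$.

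\begin{Lemma}\label{lem:frame}
Let $p\in U$.
\begin{enumerate}
\item There is a frame at $p$.
\item A frame at $p$ lies in every face $\varphi'$ with $p\in V_{\varphi'}$.
\item If $p\in\St(q)$, then a frame at $p$ is a frame at $q$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $p\in V_\varphi$, where $\varphi$ is a coset of $F_I$. Choose $g\in\varphi$ so that the number of checks $j$ with $(gy)_j^+<0$ is minimal. For $i\notin I$, at most $2r$ of these checks lie in $C(i)$. For $i\in I$, replacing $g$ by $g\iota_i$ reverses all signs in $C(i)$ and affects at most one other check. If more than $d/2$ checks in $C(i)$ were negative, this would lower the number, since $d$ is even. This proves (1).

For (2), let $g\in\varphi$ be any frame with $p\in V_\varphi$, and let $\varphi'$ be a coset of $F_{I'}$. Choose $g'\in\varphi\cap\varphi'$ and put $h=gg'\in F_I$. Suppose that $i\in\supp h\setminus I'$. All but at most $4r$ checks $j\in C(i)$ lie outside $\overline{(I\cup I')\setminus i}$. For these we have $(g'y)_j^+>0$, and so $(gy)_j^+<0$ by (\ref{equ:flip}). This is impossible for a frame. Hence $h\in F_{I'}$ and $g\in\varphi'$.

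For (3), note that $q\in V_{\varphi'}$ implies $p\in V_{\varphi'}$, and that each negative coordinate of $gq$ is negative for $gp$. Now apply (2).
\end{proof}

\begin{Lemma}\label{lem:glue}
The vector $s(p)=g\,s^0(g\dev p)$ does not depend on the frame $g$ at $p$. It defines an $F$-equivariant function $s:U\to\RR^n$.
\end{Lemma}

\begin{proof}
Let $g,g'$ be frames at $p$. Put $y=g\dev p$, $y'=g'\dev p$, $h=gg'$ and $H=\supp h$. Then $y'=hy$, and $|H|\le r$ by Lemma \ref{lem:frame} (2). We have to show that $s^0(y')=h\,s^0(y)$.

Let $i\in H$. At least $d/2$ checks $j\in C(i)$ have $(y')_j^+\ge0$. By (\ref{equ:exp}) and (\ref{equ:flip}), at least $d/2-2r\ge d/3$ of them have $y_j^+\le0$, that is, $a_j=\infty$. The same holds with the roles of $y$ and $y'$ exchanged. By (\ref{equ:exp}), any pattern of type $(I,\delta)$ satisfied by $y$ or by $y'$ therefore has $H\subset I$. Such a pattern only involves blocks outside $\overline H$, on which $y$ and $y'$ agree. Hence $\ell'=\ell$.

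By (\ref{equ:maj}), for $i\in H$ both $\Phi_i$ and $\Phi'_i$ are constant with value $3\ell$. So the fixed point $\kappa$ of $\Phi$ has $\kappa_i=3\ell$ for $i\in H$. Now let $i\notin H$ and $j\in C(i)$. If $j\in\overline H$, then $m_{ij}(\kappa)=\ell=m'_{ij}(\kappa)$. If $j\notin\overline H$, then $a_j=a'_j$, so again $m_{ij}(\kappa)=m'_{ij}(\kappa)$. Thus $\kappa$ is also fixed by $\Phi'$. We obtain $\theta'=\theta$, and $\theta_i=0$ for $i\in H$.

We have $J(y'_i)=-J(y_i)$ for $i\in H$, and $J(y'_i)=J(y_i)$ otherwise. So $s^0(y')$ is obtained from $s^0(y)$ by changing the signs of the entries in $H$, as desired. Equivariance follows because $gf$ is a frame at $fp$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We check the hypotheses of Proposition \ref{prop:crit} for the function $s$ and the sets
\[\omega_q=\{x\in\RR^n:\ s(\lambda^{-x}q)=x\},\qquad q\in Q.\]
All these data are $F$-equivariant. So in each of the following three steps, we may assume that $1$ is a frame at the point under consideration.

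\subsubsection{The sets $\omega_q$}
Let $1$ be a frame at $q$. It is then a frame at every $\lambda^{-x}q$. The endpoints $e_j^\pm(\lambda^{-x}q)$ equal $x_j$ if $q_j^\pm\neq0$, and are infinite otherwise. Consider the set of pairs $(x,\kappa)$ such that $\kappa$ is a sparse fixed point for $\lambda^{-x}q$ and the resulting value of $s^0$ is $x$. It is defined by equations between continuous, homogeneous, rational piecewise linear functions, on a finite union of rational polyhedral cones. So it is a finite union of rational polyhedral cones, and so is its projection $\omega_q$.

\subsubsection{Condition (N1)}
Let $1$ be a frame at $p$, and put $y=\dev p$ and $x=s(p)=s^0(y)$. Let $v\in\{0,\pm1\}^{2n}$ record the signs of those coordinates of $y$ whose endpoints are active, and let it be zero elsewhere. By Lemma \ref{lem:active}, the point $\lambda^{-x}v$ satisfies an optimal pattern of $y$, say of type $(I,\delta)$, and $s^0(\lambda^{-x}v)=x$.

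Let $q\in Q$ be the point $(F_I,v)$. The frame $1$ lies both in $F_I$ and in a face $\varphi$ with $p\in V_\varphi$. So $p=(F_I,y)$, and hence $p\in\St(q)$. By Lemma \ref{lem:frame} (3), $1$ is a frame at $q$. Thus $x\in\omega_q$. By the choice of $v$, we have $\lambda^xp\in D_q(0)$.

\subsubsection{Condition (N2)}
Let $x\in\omega_q$ and $p\in\lambda^{-x}D_q(c)$, and let $1$ be a frame at $p$. By Lemma \ref{lem:frame} (3), it is a frame at $q$. Choose $y'\in B^n$ with the same signs as $\dev p$ and with the following endpoints. If $q_j^\pm\neq0$, then $e_j^\pm(y')=x_j$. The remaining endpoints are
\[e_j^+(y')=\max(e_j^+(p),x_j),\qquad e_j^-(y')=\min(e_j^-(p),x_j).\]
Lemma \ref{lem:active}, applied to $y=\dev(\lambda^{-x}q)$, gives $s^0(y')=x$. The finite endpoints of $J(y')$ and $J(p)$ differ by at most $c$. So $|s(p)-x|\le Lc$ by Lemma \ref{lem:fix} (3).\vspace{\baselineskip}

By Proposition \ref{prop:crit}, the action of $\Gamma$ on the $3n$-dimensional domain $\Omega$ is polyhedral. Theorem \ref{thm:unif} and Proposition \ref{prop:top} give a proper strictly semistable $\fX$ of relative dimension $3n+1$, with geometrically irreducible strata and with $\mathcal{D}(\fX)\simeq\Delta\times Z_{n,r}$. The statements about $|X|$ follow from Theorem \ref{thm:berk}.\qed

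\section{Classification of the $m$-types of reduction complexes}\label{sec:class}
We first restate Theorem \ref{thm:main} as an approximation result.

\begin{Corollary}\label{cor:approx}
Let $W$ be a connected CW complex with finite $(m+1)$-skeleton. There are a smooth proper rigid space $X$ over $K$ with strictly semistable reduction and an $(m+1)$-connected map $|X|\to W$. If $W$ is finite, the map can be chosen to have a section up to homotopy.
\end{Corollary}

\begin{proof}
Let $\Delta$ be a finite simplicial complex homotopy equivalent to the $(m+1)$-skeleton of $W$, or to $W$ itself if $W$ is finite. Apply Theorem \ref{thm:main} with $2r\ge m$. The projection $\Delta\times Z_{n,r}\to\Delta$ is $(2r+1)$-connected and has a section.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
By Theorem \ref{thm:berk}, the space $|X|$ always has the homotopy type of a finite complex. The converse in (1) is Corollary \ref{cor:approx}, since an $(m+1)$-connected map induces an equivalence of $m$-types. Such a map also induces isomorphisms on $H_i$ for $i\le m$. For (2), take $W=\prod_iK(A_i,i)$, which has a model with finite skeleta, or take for $W$ a wedge of Moore spaces.
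\end{proof}

\begin{Example}
Let $G$ be a finitely presented group with a classifying space that has finite skeleta, for instance a finite group or a hyperbolic group. For every $m$, Corollary \ref{cor:approx} gives a smooth proper $X$ such that the universal covering of $|X|$ is $m$-connected and has deck group $G$. In Mumford's uniformisation the deck groups are free, and in Mustafin's they are linear.
\end{Example}

\begin{Remark}
Since $\Delta$ is a homotopy retract of $|X|$ in Theorem \ref{thm:main}, its cohomology with any coefficients is a direct summand of that of $|X|$ in all degrees. Hence any torsion, any non-zero cohomology operation and any non-trivial Massey product that occurs on a finite complex also occurs on a smooth proper Berkovich space with the same fundamental group.
\end{Remark}

\begin{Remark}
We do not prove that the factor $Z_{n,r}$ can be omitted. The circle acts freely on $Z_{n,r}$ by scalars, so all spaces in Theorem \ref{thm:main} have Euler characteristic zero. Whether every finite complex is homotopy equivalent to a smooth proper Berkovich space is a question that we leave open. We also make no claim that the formal schemes constructed here are algebraisable.
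\end{Remark}

\end{document}
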